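\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\epsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Kh}{\overline{K}^h}
\DeclareMathOperator{\cdim}{cdim}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Aff}{Aff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Random walks and fixed points in spaces with convex bicombings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complete, finite-dimensional metric space with a conical
geodesic bicombing, not necessarily proper. We show that if a finitely
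generated group acts on $X$ by isometries without a fixed point, then
in a rescaled limit of the action either a random walk has positive
drift, or the action dominates a fixed point free action on a
Euclidean space. The bicombing need not be invariant under the group.

We deduce the conjecture of Haettel and Osajda, that locally elliptic
actions of finitely generated groups have fixed points, for complexes
with finitely many shapes and a convex bicombing, and for all
finite-dimensional injective metric spaces. We also show that finitely
generated groups of finite exponent have a fixed point in every space
$X$ as above.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{conical bicombing} on a metric space $X$ is a map
$\sigma\colon X\times X\times[0,1]\to X$ such that
$t\mapsto\sigma(y,z,t)$ is a constant speed geodesic from $y$ to $z$,
and
\begin{equation}\label{eq:conical}
d(\sigma(y,z,t),\sigma(y',z',t))\le(1-t)\,d(y,y')+t\,d(z,z').
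\end{equation}
Every convex bicombing in the sense of Descombes and Lang \cite{DL} is
conical. We call $X$ \emph{finite-dimensional} if there is a bound on
the covering dimension of its compact subsets. We make no assumption of
local compactness, and geodesics need not be unique. Spaces with
conical bicombings include:
\begin{itemize}
\item CAT(0) spaces, and more generally Busemann spaces;
\item convex subsets of normed spaces;
\item injective metric spaces;
\item finite products and $1$-Lipschitz retracts of these spaces.
\end{itemize}

An action by isometries is \emph{locally elliptic} if each element has
bounded orbits. Haettel and Osajda \cite[Section 2.1]{HO} conjectured
that a locally elliptic action of a finitely generated group on a
finite-dimensional nonpositively curved complex has bounded orbits.
Three of the classes in their conjecture are defined by a metric
convexity condition: CAT(0) complexes, complexes with an injective
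metric, and complexes with a convex bicombing. All three have conical
bicombings, and they are the subject of this paper.

We approach the conjecture through random walks. Given a probability
measure $\mu$ on a group $G$, let $w_n=g_1\cdots g_n$ be a product of
independent elements with law $\mu$. If $G$ acts on $X$ and $\mu$ has
finite first moment, the \emph{drift} is
\[ \ell=\lim_{n\to\infty}\tfrac1n\,\E\,d(x,w_nx), \]
which does not depend on $x\in X$.

\subsection{Results}

Our basic result is an alternative for actions without fixed points. A
\emph{limit action} is obtained by taking ultralimits of rescaled
copies of the action, see Section \ref{s:limits}.

\begin{theorem}\label{t:alternative}
Every finitely generated group $G$ has a symmetric probability measure
$\mu$, of finite first moment in the word metric, with the following
property. Suppose $G$ acts by isometries, without a fixed point, on a
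complete finite-dimensional space with a conical bicombing. Then there
is a limit action on a space $X'$ such that one of the following holds.
\begin{enumerate}
\item The drift of $\mu$ on $X'$ is positive.
\item There is a point $x\in X'$ and an isometric action of $G$ on a
Euclidean space $\R^q$, $q\ge1$, such that $0$ is an interior point of
the convex hull of its orbit, and $|g\cdot0|\le d(x,gx)$ for all
$g\in G$.
\end{enumerate}
\end{theorem}

The Euclidean action in (2) has no fixed point, since otherwise the
orbit of $0$ would lie on a sphere. In case (1) we show that any given
word, evaluated on suitable random elements, moves the basepoint by an
amount proportional to its length (Theorem \ref{t:words}). This gives a
fixed point theorem. Call an action \emph{uniformly elliptic} if there
is a constant $C$ with
\begin{equation}\label{eq:uniform}
d(y,g^ky)\le C\,d(y,gy)\qquad\text{for all }g\in G,\ y\in X,\ k\in\Z.
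\end{equation}

\begin{theorem}\label{t:uniform}
Let $X$ be a complete finite-dimensional space with a conical
bicombing. Every uniformly elliptic action of a finitely generated
group on $X$ has a fixed point.
\end{theorem}

Our main application is to the conjecture. A \emph{complex of bounded
shape} is a connected, finite-dimensional simplicial complex, with a
metric bi-Lipschitz equivalent to the length metric in which all
simplices are regular with unit edges. It need not be locally finite.
Any connected complex glued affinely from finitely many isometry types
of polytopes in normed spaces is of this kind, after subdivision.

\begin{theorem}\label{t:elliptic}
A locally elliptic action of a finitely generated group $G$ on $X$ has
a fixed point in each of the following cases.
\begin{enumerate}
\item $X$ is a complex of bounded shape which admits a conical
bicombing, and $G$ acts by simplicial isometries.
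\item $X$ is a finite-dimensional injective metric space, and $G$ acts
by isometries.
\end{enumerate}
\end{theorem}

Part (2) settles the injective case of the conjecture in full. Part (1)
settles the case of convex bicombings under the usual hypothesis of
finitely many shapes. We do not remove that hypothesis for general
locally elliptic actions. For groups of finite exponent, however, no
cell structure is needed.

\begin{theorem}\label{t:laws}
Let $G$ be a finitely generated group which satisfies a non-trivial
law, or has subexponential growth. If $G$ acts by isometries without a
fixed point on a complete finite-dimensional space with a conical
bicombing, then a finite index subgroup of $G$ maps onto $\Z$. In
particular, if $G$ has finite exponent, then all its isometric actions
on such spaces have fixed points.
\end{theorem}

\begin{corollary}\label{c:torsion}
Let $\Gamma$ act by isometries on a complete finite-dimensional space
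with a conical bicombing, with point stabilizers of bounded order. Then
every torsion subgroup of $\Gamma$ is finite. This applies to every
properly discontinuous cocompact action.
\end{corollary}

\subsection{Examples and discussion}

\emph{CAT(0) spaces.} Norin, Osajda and Przytycki \cite{NOP} treated
two-dimensional complexes. Izeki \cite{Ize} showed that, for proper
spaces and spaces of finite telescopic dimension, zero drift forces a
fixed point at infinity or an invariant flat. Izeki and Karlsson
\cite{IK} applied this to torsion groups of subexponential growth. For
groups of finite exponent and torsion subgroups of CAT(0) groups, see
Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW}. The closest earlier
result is due to Schillewaert \cite{Sch}, whose local-to-global fixed
point theorem for CAT(0) spaces with a uniform elliptic gap applies to
piecewise Euclidean complexes with finitely many shapes. Condition
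\eqref{eq:uniform} is a version of that gap.

The division into zero and positive drift comes from these papers, and
we claim no novelty for our fixed point theorems in the CAT(0) case.
The usual CAT(0) tools are angles, nearest point projections and unique
circumcenters, and \eqref{eq:conical} provides none of them. For
example, in the plane with the $\ell^\infty$ norm there are closed
local geodesics, and a geodesic can lie in a sphere. Both halves of the
argument therefore need new proofs.

\emph{Injective spaces.} A metric space is injective if $1$-Lipschitz
maps into it always extend to $1$-Lipschitz maps on larger domains.
Such spaces are complete and have conical bicombings, by Lang
\cite{Lan}. Haettel and Osajda \cite{HO} proved their conjecture for
graphs whose injective hull is finite-dimensional, using clique paths
in Helly graphs. Since isometries extend to the injective hull, Theorem
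\ref{t:elliptic}(2) extends their theorem from graphs to arbitrary
metric spaces.

\emph{Other complexes.} Theorem \ref{t:elliptic}(1) allows any norm on
the cells. It covers, for instance, the Busemann $\ell^p$ complexes of
Haettel, Hoda and Petyt \cite{HHP} and the CUB complexes of Haettel
\cite{Hae} with finitely many shapes, some of which are also covered by
\cite{HO}. The conjecture includes combinatorially defined classes as
well, such as systolic complexes and weakly modular graphs, which we do
not consider. See Duda and Gui \cite{DG} for small cancellation
complexes.

\emph{The hypotheses.} Finite dimension is necessary, as infinite
Burnside groups act without fixed points on infinite-dimensional CAT(0)
cube complexes \cite{Osa}. Uniformity is necessary in Theorem
\ref{t:uniform}, as there are finitely generated locally elliptic
groups of isometries of $\R^4$ with no fixed point, see
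\cite[Section 2.3]{HO}.

\subsection{Outline of the argument}

\emph{Horofunctions.} Our starting point is the method of Maher and
Tiozzo \cite{MT} for random walks on non-proper hyperbolic spaces. With
the topology of pointwise convergence, the horofunctions of any
separable metric space form a compact metrizable space, which therefore
carries a stationary measure. The price is that some horofunctions may
be degenerate, and one must show that these do no harm. In our setting
the degenerate horofunction is the constant one, which does occur in
Hilbert space. We exclude it using finite dimension.

\emph{Zero drift.} If the drift is zero and the orbit map is harmonic,
then a stationary measure is carried by horofunctions which are
harmonic on the orbit, as in \cite{Ize}. Without CAT(0) geometry this
says little about their values off the orbit. We therefore replace the
barycenter by an averaging map $T$ in which \emph{every} iterated
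convex combination of orbit points appears with positive weight. At a
fixed point of $T$, harmonicity forces equality in all the convexity
inequalities at once, so the horofunction is affine on the convex hull
of the orbit. The affine functions give the Euclidean action.

\emph{Positive drift.} Here the sample path is nearly geodesic at large
scales, and we need a substitute for the fact that local geodesics are
geodesics. Suppose a horofunction increases at unit speed along a
geodesic up to some point, and then slows down. We show that this costs
one dimension, so it can happen at only boundedly many scales. At the
remaining scales consecutive shadows are nested, much as in a
hyperbolic space.

\emph{Plan of the paper.} Section \ref{s:background} treats limits and
dimension, and Section \ref{s:horo} contains the geometry of
horofunctions. Theorem \ref{t:alternative} is proved in Section
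\ref{s:zero}, and positive drift is studied in Section
\ref{s:positive}. The fixed point theorems are deduced in Section
\ref{s:applications}.

\section{Background on spaces with bicombings}\label{s:background}

\subsection{Notation}

Throughout, $X$ is a complete metric space with a conical bicombing
$\sigma$. Note that $\sigma$ is continuous. A subset is \emph{convex}
if it is closed under $\sigma$. A function $f$ on a convex subset is
\emph{convex} if
\[ f(\sigma(y,z,t))\le(1-t)f(y)+tf(z), \]
and \emph{affine} if equality always holds. By \eqref{eq:conical},
distance functions $d(p,\cdot)$ are convex, and hence so are balls.

When a finitely generated group $G$ acts on $X$ by isometries, we fix a
finite symmetric generating set $S$ and write
$D(y)=\max_{s\in S}d(y,sy)$.

\subsection{Rescaled limits}\label{s:limits}

Fix a non-principal ultrafilter. Given $y_n\in X$ and $\lambda_n>0$,
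the ultralimit of the pointed spaces $(X,d/\lambda_n,y_n)$ is called a
\emph{rescaled limit} of $X$, see \cite[I.5]{BH}. It is complete, and
$\sigma$ induces a conical bicombing on it. If $D(y_n)\le\lambda_n$,
then $G$ acts on it by isometries. A \emph{limit action} is the result
of applying this construction finitely many times. Condition
\eqref{eq:uniform} passes to limit actions. The following lemma is
standard, see for example \cite{Gro}.

\begin{lemma}\label{l:displacement}
If $G$ has no fixed point in $X$, then there is a limit action in which
$D\ge1/2$ everywhere.
\end{lemma}

\begin{proof}
For each $n$ there is a point $y_n$ such that $D\ge D(y_n)/2$ on the
ball of radius $nD(y_n)$ about $y_n$. Otherwise there would be a
sequence with $d(z_i,z_{i+1})\le nD(z_i)$ and $D(z_{i+1})<D(z_i)/2$,
and it would converge to a fixed point. Take $\lambda_n=D(y_n)$.
\end{proof}

\subsection{Cubes and dimension}

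\begin{definition}
A \emph{nondegenerate $k$-cube} in $X$ is a continuous map
$c\colon[0,1]^k\to X$ under which each pair of opposite faces has
disjoint images. We write $\cdim X$ for the supremum of those $k$ for
which one exists.
\end{definition}

A point is a nondegenerate $0$-cube. By compactness, the images of
opposite faces are a positive distance apart.

\begin{lemma}\label{l:dimension}
If $X$ is finite-dimensional, then $\cdim X<\infty$. If $X'$ is a
rescaled limit of $X$, then $\cdim X'\le\cdim X$.
\end{lemma}

Compare Kleiner \cite{Kle} for CAT(0) spaces.

\begin{proof}
Lebesgue's covering theorem says that a finite open cover of $[0,1]^k$,
no member of which meets two opposite faces, has multiplicity at least
$k+1$. Pulling back fine covers, we see that the image of a
nondegenerate $k$-cube has covering dimension at least $k$. This proves
the first claim.

Let $c$ be a nondegenerate $k$-cube in $X'$, with images of opposite
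faces more than $3s>0$ apart. Divide $[0,1]^k$ into a grid whose cells
have images of diameter less than $s$. For a suitable $n$ we can assign
points $z_v\in(X,d/\lambda_n)$ to the grid vertices, so that vertices
of a common cell give points less than $s$ apart, and vertices on
opposite faces give points more than $3s$ apart. Extend to a continuous
map on $[0,1]^k$ by interpolating with $\sigma$ in the first
coordinate, then in the second, and so on. Balls are convex, so the
image of a point $u$ is within $s$ of $z_v$, for any vertex $v$ of the
smallest grid face containing $u$. The resulting cube is nondegenerate.
\end{proof}

We produce nondegenerate cubes by coning.

\begin{lemma}\label{l:cone}
Let $K\subset X$ be convex, and let $c$ be a nondegenerate $k$-cube in
$K$. Let $f$ be a convex function on $K$ which equals a constant $a$ on
the image of $c$, and let $e\in K$ satisfy $f(e)<a$. Then for small
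$\tau>0$, the map $(u,t)\mapsto\sigma(c(u),e,\tau t)$ is a
nondegenerate $(k+1)$-cube.
\end{lemma}

\begin{proof}
On the face $t=0$ we have $f=a$, and on the face $t=1$ we have
$f\le a-\tau(a-f(e))<a$. The image of $(u,t)$ is within
$\tau\max_u d(c(u),e)$ of $c(u)$, so the other pairs of faces remain
disjoint when $\tau$ is small.
\end{proof}

\section{Horofunctions}\label{s:horo}

Let $K$ be a separable metric space with basepoint $x$. For $p\in K$
put $\rho_p(z)=d(z,p)-d(x,p)$, and let $\Kh$ be the closure of
$\{\rho_p:p\in K\}$ under pointwise convergence. Its elements are
\emph{horofunctions}. They are $1$-Lipschitz and vanish at $x$. The
space $\Kh$ is compact and metrizable, convergence in it is uniform on
compact sets, and isometries of $K$ act on it by the homeomorphisms
\[ (g.h)(z)=h(g^{-1}z)-h(g^{-1}x), \]
which satisfy $g.\rho_p=\rho_{gp}$, see \cite[Section 3]{MT}. Being
limits of normalized distance functions, horofunctions are convex for
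\emph{every} conical bicombing on $K$.

\subsection{Constant and affine functions}

\begin{proposition}\label{p:constant}
Suppose $\cdim X<\infty$, and let $K\subset X$ be a separable convex
set with more than one point. Then no element of $\Kh$ is constant.
\end{proposition}

This is a form of the normal structure of Brodskii and Milman
\cite{BM}.

\begin{proof}
Suppose that $\rho_{p_n}\to0$, and put $r_n=d(x,p_n)$. Then
$\liminf r_n>0$, since otherwise a subsequence of $\rho_{p_n}$ would
converge to the non-constant function $d(x,\cdot)$.

Let $c$ be a nondegenerate cube in $K$ of the largest possible
dimension. Choose $0<s<\liminf r_n$ so that the images of opposite
faces are more than $4s$ apart. Fix $n$ with $r_n>s$ and
$|d(c(u),p_n)-r_n|\le s/4$ for all $u$. Put $\tau=s/r_n$ and
$c'(u,t)=\sigma(c(u),p_n,\tau t)$. Then $d(c'(u,t),c(u))\le2s$, so the
old pairs of faces remain disjoint. Also
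\[ d(c'(u,0),p_n)\ge r_n-s/4,\qquad
d(c'(u,1),p_n)=(1-\tau)d(c(u),p_n)\le r_n-3s/4. \]
So $c'$ is a nondegenerate cube in $K$ of larger dimension, a
contradiction.
\end{proof}

\begin{proposition}\label{p:affine}
If $K\subset X$ is convex and non-empty, then the space of affine
functions on $K$, modulo constants, has dimension at most $\cdim X$.
\end{proposition}

\begin{proof}
Suppose the dimension is at least $k$. For $0\le j\le k$ we find points
$z_0,\dots,z_j\in K$ and a nondegenerate $j$-cube in the smallest
convex set containing them. For $j=0$ take any point. Given
$z_0,\dots,z_{j-1}$, linear algebra provides a non-zero affine function
$f$ which vanishes at these points, and hence on the $(j-1)$-cube.
After changing the sign of $f$ if necessary, there is $z_j\in K$ with
$f(z_j)<0$. Apply Lemma \ref{l:cone} with $e=z_j$.
\end{proof}

\subsection{Horofunctions along geodesics}

\begin{proposition}\label{p:ladder}
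Let $e_0,\dots,e_k\in X$ satisfy
$d(e_0,e_k)=\sum_{j=1}^k d(e_{j-1},e_j)$. Suppose that for
$1\le j\le k$ there is a convex $1$-Lipschitz function $h_j$ on $X$
with
\[ h_j(e_0)=0,\qquad h_j(e_{j-1})=d(e_0,e_{j-1}),\qquad
h_j(e_j)<d(e_0,e_j). \]
Then $\cdim X\ge k$.
\end{proposition}

\begin{proof}
Let $I_j=\{z:d(e_0,z)+d(z,e_j)=d(e_0,e_j)\}$. By the triangle
inequality, $I_{j-1}\subset I_j$, and any geodesic from a point of
$I_j$ to $e_j$ lies in $I_j$. We show by induction that $I_j$ contains
a nondegenerate $j$-cube, the case $j=0$ being trivial.

For $z\in I_{j-1}$, the Lipschitz condition gives
\[ d(e_0,z)\ge h_j(z)\ge h_j(e_{j-1})-d(z,e_{j-1})=d(e_0,z). \]
So the convex function $f=h_j+d(\cdot,e_j)$ is equal to $d(e_0,e_j)$ on
$I_{j-1}$, while $f(e_j)<d(e_0,e_j)$. By Lemma \ref{l:cone}, coning a
nondegenerate $(j-1)$-cube in $I_{j-1}$ towards $e_j$ gives a
nondegenerate $j$-cube in $I_j$.
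\end{proof}

\subsection{Nested shadows}

For $y,z\in X$ and $a\in\R$, define the \emph{shadow}
\[ S(y,z;a)=\{p\in X:d(p,z)-d(p,y)\ge a\}. \]
Up to a change of parameter, this is the shadow of $y$ seen from $z$ in
the sense of \cite{MT}. We say that a triple $(y,y',y'')$ is
\emph{$(\theta,\theta')$-nested at scale $r$} if
\[ S(y,y';(1-\theta)r)\subset S(y',y'';(1-\theta')r). \]

\begin{proposition}\label{p:nested}
Suppose $\cdim X=n<\infty$. For every $\theta'\in(0,1)$ and every
integer $L\ge1$, there is $\theta\in(0,\theta')$ with the following
property. Let $r>0$, and let $z_0,\dots,z_{2^L}\in X$ satisfy
\begin{equation}\label{eq:straight}
\big|\,d(z_s,z_t)-r|s-t|\,\big|\le\theta r\qquad\text{for all }s,t.
\end{equation}
Then $(z_0,z_{2^i},z_{2^{i+1}})$ is $(\theta,\theta')$-nested at scale
$2^ir$, for all but at most $n$ of the indices $0\le i<L$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\theta\to0$.
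Passing to a subsequence, we may assume that nesting fails for the same
indices $i_1<\dots<i_{n+1}$ in each of them. For each $j$, choose a
point $p_j$ which lies in the first shadow for $i_j$ but not in the
second.

Let $X'$ be the rescaled limit with basepoints $z_0$ and scales $r$.
The points $z_s$ define points of $X'$, denoted by the same letters,
with $d(z_s,z_t)=|s-t|$. The functions $(d(p_j,\cdot)-d(p_j,z_0))/r$
define a convex $1$-Lipschitz function $h_j$ on $X'$, even if $p_j$
escapes to infinity. It satisfies
\[ h_j(z_0)=0,\qquad h_j(z_{2^{i_j}})=2^{i_j},\qquad
h_j(z_{2^{i_j+1}})\le(2-\theta')2^{i_j}. \]
The first two equalities force $h_j(z_s)=s$ for all $s\le2^{i_j}$.
Since $i_{j-1}+1\le i_j$, Proposition \ref{p:ladder} applies to
$e_0=z_0$ and $e_j=z_{2^{i_j+1}}$. It gives $\cdim X'\ge n+1$,
contradicting Lemma \ref{l:dimension}.
\end{proof}

\section{Zero drift}\label{s:zero}

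This section proves Theorem \ref{t:alternative}, in three steps.
\begin{enumerate}
\item The drift is an integral over a stationary measure on
horofunctions (Lemma \ref{l:stationary}).
\item If the drift is zero, then the averaging map $T$ has almost fixed
points (Lemma \ref{l:almost}), and so has a fixed point in a limit
action.
\item At a fixed point of $T$, zero drift makes almost every
horofunction affine, and this yields the Euclidean action (Proposition
\ref{p:euclidean}).
\end{enumerate}

\subsection{Stationary measures}

A probability measure $\nu$ on a $G$-space is \emph{$\mu$-stationary}
if $\sum_g\mu(g)\,g\nu=\nu$. The formula below goes back to Karlsson
and Ledrappier \cite{KL}.

\begin{lemma}\label{l:stationary}
Let a countable group $G$ act by isometries on a separable metric space
$K$ with basepoint $x$. Let $\mu$ be symmetric, with finite first
moment and drift $\ell$. Then there is a $\mu$-stationary measure $\nu$
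on $\Kh$ with
\[ \int\sum_g\mu(g)\,h(gx)\,d\nu(h)=\ell. \]
\end{lemma}

\begin{proof}
Let $\nu_N$ be the average of the laws of $\rho_{w_nx}$ for
$0\le n<N$, and let $\nu$ be a weak limit point of these measures. It
is stationary. The integrand $\beta(h)=\sum_g\mu(g)h(gx)$ is
continuous, because $|h(gx)|\le d(x,gx)$. Put $L_n=\E\,d(x,w_nx)$.
Since $\mu$ is symmetric, $\E\,\beta(\rho_{w_nx})=L_{n+1}-L_n$.
Therefore $\int\beta\,d\nu_N=L_N/N$, which tends to $\ell$.
\end{proof}

\subsection{The averaging map}

Let $G$ be finitely generated and act on $X$ by isometries. As $G$ need
not preserve $\sigma$, we work with all of the conical bicombings
\[ \sigma^g(y,z,t)=g\,\sigma(g^{-1}y,g^{-1}z,t),\qquad g\in G. \]
A set or function is \emph{$G$-convex} if it is convex for every
$\sigma^g$, and \emph{$G$-affine} functions are defined likewise.

Define formal \emph{expressions} inductively. Each element of $G$ is an
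expression, called a \emph{letter}. If $U$ and $V$ are expressions,
$g\in G$, and $t\in(0,1)$ is rational, then $[U,V]_{g,t}$ is an
expression. An expression $V$ determines a $1$-Lipschitz map
$y\mapsto Vy$ of $X$, where letters act as usual, and a finitely
supported probability measure $m_V$ on $G$, where letters give point
masses. These are defined by
\[ [U,V]_{g,t}\,y=\sigma^g(Uy,Vy,t),\qquad
m_{[U,V]_{g,t}}=(1-t)m_U+t\,m_V. \]
By induction, every $G$-convex function $f$ satisfies
\begin{equation}\label{eq:jensen}
f(Vy)\le\sum_g m_V(g)f(gy).
\end{equation}
Let $V^*$ be obtained from $V$ by inverting each letter, so that
$m_{V^*}(g)=m_V(g^{-1})$.

There are countably many expressions. List all of them as
$V_1,V_2,\dots$, repeating the identity letter often enough that every
letter of $V_j$ has word length at most $j$. Put
$U_j=[V_j,V_j^*]_{1,1/2}$, and
\begin{equation}\label{eq:mu}
\mu=\sum_{j\ge1}2^{-j}m_{U_j}.
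\end{equation}
This probability measure is symmetric, has full support and has finite
first moment. It does not depend on the action, and it is the measure
in Theorem \ref{t:alternative}. Now define
\[ T_ky=\sigma\big(U_1y,\ \sigma(U_2y,\ \dots\,
\sigma(U_ky,y,\tfrac12)\dots,\tfrac12),\ \tfrac12\big). \]
Applying \eqref{eq:jensen} to $d(y,\cdot)$ gives $d(y,U_ky)\le kD(y)$,
and so by \eqref{eq:conical},
\begin{equation}\label{eq:tail}
d(T_ky,T_{k-1}y)\le k2^{-k}D(y).
\end{equation}
Hence $Ty=\lim_k T_ky$ exists. The \emph{averaging map} $T$ is
$1$-Lipschitz, and every $G$-convex Lipschitz function satisfies
\begin{equation}\label{eq:T}
f(Ty)\le\sum_{j\ge1}2^{-j-1}\big(f(V_jy)+f(V_j^*y)\big)
\le\sum_g\mu(g)f(gy).
\end{equation}
Here $f$ need only be defined on a closed, invariant, $G$-convex set
containing $y$. By \eqref{eq:tail}, the averaging map of a rescaled
limit of the action is the ultralimit of the maps $T$.

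The next lemma is the discounting argument of Kohlberg and Neyman
\cite{KN}, which Gaubert and Vigeral \cite{GV} extended to metric
spaces.

\begin{lemma}\label{l:almost}
Let $m$ be a probability measure on $G$ with finite first moment and
zero drift. Let $R\colon X\to X$ be a $1$-Lipschitz map such that
$d(p,Ry)\le\sum_g m(g)d(p,gy)$ for all $p,y\in X$. Then
$\inf_y d(y,Ry)=0$.
\end{lemma}

\begin{proof}
Fix $x\in X$ and $\e\in(0,1)$. The map $y\mapsto\sigma(Ry,x,\e)$ is
$(1-\e)$-Lipschitz, so it has a fixed point $y$. For $w\in G$,
convexity of the distance to $w^{-1}x$ gives
\[ d(x,wy)\le\e\,d(x,wx)+(1-\e)\sum_g m(g)\,d(x,wgy). \]
Let $(w_n)$ be the random walk with law $m$, and put
$L_n=\E\,d(x,w_nx)$ and $A_n=\E\,d(x,w_ny)$. Then
$A_n\le\e L_n+(1-\e)A_{n+1}$. As $A_n$ grows at most linearly,
iteration gives $d(x,y)\le\e\sum_n(1-\e)^nL_n$. Therefore
\[ d(y,Ry)=\frac{\e}{1-\e}\,d(x,y)
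\le\frac{\e^2}{1-\e}\sum_{n\ge0}(1-\e)^nL_n. \]
Since $L_n=o(n)$, the right hand side tends to zero with $\e$.
\end{proof}

\subsection{The Euclidean action}

\begin{proposition}\label{p:euclidean}
Suppose that $\cdim X<\infty$, and that the measure \eqref{eq:mu} has
zero drift on $X$. Let $x$ be fixed by $T$ but not by $G$. Then
conclusion (2) of Theorem \ref{t:alternative} holds for $x$.
\end{proposition}

\begin{proof}
Let $K$ be the closure of the set of points $Vx$, where $V$ ranges over
all expressions. It is separable and $G$-convex, and it contains the
orbit $Gx$, so it has more than one point. It is $G$-invariant, because
$a\,\sigma^g(y,z,t)=\sigma^{ag}(ay,az,t)$ for $a\in G$.

Every $h\in\Kh$ is $G$-convex, so by \eqref{eq:T},
\[ 0=h(x)=h(Tx)\le\sum_g\mu(g)h(gx). \]
By Lemma \ref{l:stationary} the right hand side has integral zero, so
it vanishes for $\nu$-almost every $h$. Fix such an $h$. Both
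inequalities in \eqref{eq:T} are then equalities. Every expression
occurs in \eqref{eq:T} with positive weight, so equality holds in
\eqref{eq:jensen} for all of them:
\[ h(Vx)=\sum_g m_V(g)h(gx). \]
Applied to $U$, $V$ and $[U,V]_{g,t}$, this gives
\[ h(\sigma^g(Ux,Vx,t))=(1-t)h(Ux)+t\,h(Vx). \]
By continuity, $h$ is $G$-affine on $K$.

Let $\Aff$ be the space of $G$-affine Lipschitz functions on $K$,
modulo constants, normed by the Lipschitz constant. It is non-zero by
Proposition \ref{p:constant} applied to $h$, and finite-dimensional by
Proposition \ref{p:affine}. Let $E$ be its dual. For $g\in G$,
$\xi\in E$ and $f\in\Aff$, define
\[ (\pi(g)\xi)(f)=\xi(f\circ g),\qquad b(g)(f)=f(gx)-f(x). \]
Then $\pi$ is a representation by linear isometries,
$b(gg')=b(g)+\pi(g)b(g')$, and $\|b(g)\|\le d(x,gx)$. Since $\pi(G)$ is
relatively compact, it preserves a Euclidean norm
$|\cdot|\le\|\cdot\|$. So $g\cdot\xi=\pi(g)\xi+b(g)$ is an isometric
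action on a Euclidean space, with $|g\cdot0|\le d(x,gx)$.

If $0$ were not interior to the convex hull of $b(G)$, there would be a
non-zero $f\in\Aff$ with $f(gx)\ge f(x)$ for all $g$. Applying
\eqref{eq:T} to $f$ and $-f$ gives $\sum_g\mu(g)f(gx)=f(x)$. As $\mu$
has full support, $f$ is constant on $Gx$, and hence on $K$. This is a
contradiction.
\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem \ref{t:alternative}]
By Lemma \ref{l:displacement} there is a limit action on a space $X_1$
with $D\ge1/2$. If $\mu$ has positive drift on $X_1$, we are done.
Otherwise, \eqref{eq:T} and Lemma \ref{l:almost} give points
$y_n\in X_1$ with $d(y_n,Ty_n)\to0$. Let $X_2$ be the rescaled limit
with basepoints $y_n$ and scales $D(y_n)\ge1/2$. Its basepoint $x$
satisfies $Tx=x$ and $D(x)=1$, and $\cdim X_2<\infty$ by Lemma
\ref{l:dimension}. Either $\mu$ has positive drift on $X_2$, or
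Proposition \ref{p:euclidean} applies.
\end{proof}

\section{Positive drift}\label{s:positive}

\begin{theorem}\label{t:words}
Let a countable group $G$ act by isometries on $X$, where
$\cdim X<\infty$, and let $x\in X$. Suppose that some symmetric measure
$\mu$ with finite first moment has drift $\ell>0$. Then for every
non-trivial reduced word $W$ in two letters and their inverses, there
are $a,b\in G$ with
\[ d(x,W(a,b)x)\ge\frac{|W|}{3}\max\{d(x,ax),d(x,bx)\}>0. \]
\end{theorem}

\begin{proof}
Put $n=\cdim X$, $N=2|W|$ and $L=4N(n+1)$. Let $\theta_N=1/2$. For
$j=N-1,\dots,1$ in turn, let $\theta_j<\theta_{j+1}$ be given by
Proposition \ref{p:nested} for $\theta'=\theta_{j+1}$ and this $L$.

We first choose a scale at which shadows are likely to be nested. Let
$\mu_m$ be the law of $w_m$. For independent $u,v$ with law $\mu_m$,
let $q_j(m)$ be the probability that $(x,ux,uvx)$ is not
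$(\theta_j,\theta_{j+1})$-nested at scale $\ell m$. This triple has the
same law as $(x,w_mx,w_{2m}x)$.

By Kingman's subadditive ergodic theorem, $d(x,w_mx)/m\to\ell$ in
probability. So, with probability tending to one as $M\to\infty$, the
points $z_s=w_{sM}x$, $0\le s\le2^L$, satisfy \eqref{eq:straight} with
$r=\ell M$ and $\theta=\theta_1$, and hence with every $\theta_j$.
Taking expectations in Proposition \ref{p:nested}, for large $M$ we get
\[ \sum_{i=0}^{L-1}q_j(2^iM)\le n+1\qquad(1\le j<N). \]
Sum over $j$ and average over $i$. We find arbitrarily large $m$ with
\begin{equation}\label{eq:scale}
\sum_{j=1}^{N-1}q_j(m)\le\frac{N(n+1)}{L}=\frac14.
\end{equation}

For such an $m$, let $u_1,\dots,u_4$ be independent with law $\mu_m$,
and put $a=u_1u_2$ and $b=u_3u_4$. Expanding gives
$W(a,b)=v_1\cdots v_N$, where each $v_j$ is some $u_i^{\pm1}$. Since
$W$ is reduced, consecutive factors involve different indices $i$.
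Since $\mu$ is symmetric, each pair $(v_j,v_{j+1})$ has law
$\mu_m\times\mu_m$. By \eqref{eq:scale}, if $m$ is large, then with
positive probability both of the following hold:
\begin{enumerate}
\item $|d(x,u_ix)-\ell m|\le\theta_1\ell m$ for $1\le i\le4$;
\item $(x,v_jx,v_jv_{j+1}x)$ is $(\theta_j,\theta_{j+1})$-nested at
scale $\ell m$ for $1\le j<N$.
\end{enumerate}
Fix such an outcome, and put $y_0=x$ and $y_j=v_1\cdots v_jx$. By (1),
the point $x$ lies in $S(y_0,y_1;(1-\theta_1)\ell m)$. Nesting is
invariant under isometries, so by (2) and induction, $x$ lies in
$S(y_{j-1},y_j;(1-\theta_j)\ell m)$ for all $j\le N$. Hence
\[ d(x,y_N)=\sum_{j=1}^N\big(d(x,y_j)-d(x,y_{j-1})\big)
\ge\frac{N\ell m}{2}=|W|\,\ell m. \]
By (1), the elements $a$ and $b$ move $x$ by at most $3\ell m$. They do
not both fix $x$, since $y_N\ne x$.
\end{proof}

\section{Applications}\label{s:applications}

By Lemma \ref{l:dimension}, Theorem \ref{t:words} applies to the limit
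action in case (1) of Theorem \ref{t:alternative}.

\subsection{Uniformly elliptic actions}

\begin{proof}[Proof of Theorem \ref{t:uniform}]
Suppose there is no fixed point. The limit action given by Theorem
\ref{t:alternative} still satisfies \eqref{eq:uniform}. In case (1),
Theorem \ref{t:words} for the word $a^N$ with $N>3C$ contradicts
\eqref{eq:uniform}.

In case (2), write the Euclidean action as
$g\cdot\xi=\pi(g)\xi+b(g)$. We construct elements with a long
translation part and a small rotation part. As $0$ is interior to the
convex hull of $b(G)$, there are a finite set $F\subset G$ and $c>0$
such that $\max_{s\in F}\langle b(s),u\rangle\ge c$ for all unit
vectors $u$. Fix a unit vector $u$. Starting from $g_0=1$, put
$g_j=g_{j-1}s_j$, where $s_j\in F$ satisfies
$\langle\pi(g_{j-1})b(s_j),u\rangle\ge c$. Then
\[ |b(g_j)|\ge cj,\qquad d(x,g_jx)\le Aj, \]
where $A=\max_{s\in F}d(x,sx)$.

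Fix an integer $N>2CA/c$. Since $\pi(G)$ is totally bounded, there are
elements $f_j$, taken from a finite subset of $G$, such that
$a_j=g_jf_j$ satisfies $\|\pi(a_j)-1\|\le1/N$. Then
$\|\pi(a_j)^i-1\|\le i/N$, and so
\[ |b(a_j^N)|=\Big|\sum_{i=0}^{N-1}\pi(a_j)^ib(a_j)\Big|
\ge\frac N2\,|b(a_j)|. \]
Using \eqref{eq:uniform}, as $j\to\infty$ we obtain
\[ \frac N2\,(cj-O(1))\le d(x,a_j^Nx)\le C\,d(x,a_jx)\le C(Aj+O(1)). \]
This contradicts the choice of $N$.
\end{proof}

\subsection{Complexes of bounded shape}

A complex of bounded shape is complete \cite[I.7.13]{BH}. It is
finite-dimensional in our sense, because open stars in iterated
barycentric subdivisions give arbitrarily fine covers of bounded
multiplicity. So Theorem \ref{t:elliptic}(1) follows from Theorem
\ref{t:uniform} and the next proposition. Compare \cite{Sch} for the
CAT(0) case.

\begin{proposition}\label{p:complex}
Let $X$ be a complex of bounded shape with a conical bicombing. There
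is a constant $C$ such that every simplicial isometry $g$ with bounded
orbits satisfies $d(y,g^ky)\le C\,d(y,gy)$ for all $y$ and $k$.
\end{proposition}

\begin{proof}
Pass to the barycentric subdivision, so that a vertex $v$ with
$gv\ne v$ never lies in a common simplex with $gv$. Regard points as
probability vectors on the vertex set, and let $d_1$ be the length
metric induced by the $\ell^1$ norm. There is $\Lambda\ge1$ with
$\Lambda^{-1}d_1\le d\le\Lambda d_1$.

For $z\in X$, let $\tau$ be the total weight which $z$ gives to
vertices not fixed by $g$. No such vertex is in the support of both $z$
and $gz$, so $d_1(z,gz)\ge\|z-gz\|_1=2\tau$. If $\tau<1$, then deleting
these weights and renormalizing gives a fixed point of $g$ in the same
simplex, at $\ell^1$ distance $2\tau$ from $z$. We conclude that
\begin{equation}\label{eq:local}
d(z,gz)<2/\Lambda\quad\Longrightarrow\quad
\Fix(g)\ne\emptyset\ \text{ and }\
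d(z,\Fix(g))\le\Lambda^2d(z,gz).
\end{equation}
Lemma \ref{l:almost}, applied to $R=g$ and the point mass at $g$, shows
that $\inf_z d(z,gz)=0$. So $g$ has a fixed point.

We now extend \eqref{eq:local} to all of $X$, by contracting towards a
fixed point almost equivariantly. Let $y\in X$, and fix $t\in(0,1)$
with $t\,d(y,gy)<2/\Lambda$. Let $o\in\Fix(g)$, put $r=d(o,y)$, and let
$B$ be the closed ball of radius $r$ about $o$. Let $\mathcal M$ be the
set of $t$-Lipschitz maps $\phi\colon B\to B$ which move each point by
at most $(1-t)r$. It is complete in the supremum metric, and contains
$\phi_0=\sigma(o,\cdot,t)$. For $\e\in(0,1)$, the pointwise formula
\[ \phi\mapsto\sigma(g\phi g^{-1},\phi_0,\e) \]
defines a $(1-\e)$-Lipschitz map of $\mathcal M$ to itself, by
\eqref{eq:conical}. Its fixed point $\phi$ satisfies
$d(\phi(gy),g\phi(y))\le2r\e$. So $z=\phi(y)$ satisfies
\[ d(y,z)\le(1-t)r,\qquad d(z,gz)\le t\,d(y,gy)+2r\e. \]
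Apply \eqref{eq:local} to $z$ for small $\e$, and let $\e\to0$. This
gives
\[ d(y,\Fix(g))\le(1-t)\,d(y,o)+\Lambda^2t\,d(y,gy). \]
Taking the infimum over $o$ gives $d(y,\Fix(g))\le\Lambda^2d(y,gy)$, so
we may take $C=2\Lambda^2$.
\end{proof}

\subsection{Injective spaces}

Let $X$ be injective, with compact subsets of dimension at most $n$.
The injective hull of a finite subset of $X$ is compact and embeds in
$X$ \cite{Lan}, so it has dimension at most $n$. We use the following
theorem of Dress \cite{Dre}, in the form given by J{\o}rgensen and Lang
\cite{JL}.

\begin{theorem}\label{t:dress}
Suppose that the injective hull of each finite subset of a metric space
has dimension at most $n$. Let $(z_i)_{i\in I}$ be a family of $2(n+1)$
points, and let $\iota$ be a fixed point free involution of $I$. Then
there is a permutation $\alpha\ne\iota$ of $I$ with
\[ \sum_i d(z_i,z_{\iota(i)})\le\sum_i d(z_i,z_{\alpha(i)}). \]
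\end{theorem}

Theorem \ref{t:elliptic}(2) follows from Theorem \ref{t:uniform} and
the next proposition.

\begin{proposition}\label{p:injective}
With $X$ and $n$ as above, every isometry $g$ with bounded orbits
satisfies $d(y,g^ky)\le n\,d(y,gy)$ for all $y$ and $k$.
\end{proposition}

\begin{proof}
Put $\psi(k)=d(y,g^ky)$ and $\delta=\psi(1)$, and suppose that
$\sup\psi>n\delta$. For $\e>0$, let $k$ be the least non-negative
integer maximizing $\psi(k)-\e k$. It exists because $\psi$ is bounded.
As $\e\to0$ we have $\psi(k)\to\sup\psi$, so we may fix $\e$ with
$\psi(k)>n\delta+2n\e$. In particular $k>n$.

For $0\le i\le n$, consider the points $p_i=g^iy$ and $q_i=g^{k+i}y$,
and give them the weights
\[ \omega(p_i)=\psi(k)/2-\e i,\qquad \omega(q_i)=\psi(k)/2+\e i. \]
By the choice of $k$,
\[ d(p_i,q_j)=\psi(k+j-i)\le\psi(k)+\e(j-i)=\omega(p_i)+\omega(q_j), \]
with equality if $j=i$ and strict inequality if $j<i$. The distances
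$d(p_i,p_j)$ and $d(q_i,q_j)$ are at most $n\delta$, which is strictly
less than the sum of any two weights.

Therefore, for any permutation $\alpha$ of this family, the sum
$\sum_z d(z,\alpha z)$ is at most $2\sum_z\omega(z)$. Equality holds
for the involution $\iota$ exchanging $p_i$ and $q_i$. Conversely,
equality requires $\alpha$ to send each $p_i$ to some $q_j$ with
$j\ge i$, and each $q_j$ to some $p_i$ with $i\le j$, which forces
$\alpha=\iota$. This contradicts Theorem \ref{t:dress}.
\end{proof}

\subsection{Laws, growth and torsion}

\begin{proof}[Proof of Theorem \ref{t:laws}]
We first exclude case (1) of Theorem \ref{t:alternative}. A group with
a non-trivial law has one in two variables, since every free group of
finite rank embeds in the free group of rank two. Such a law
contradicts Theorem \ref{t:words}.

For subexponential growth we follow \cite{KL}. On such a group, bounded
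harmonic functions for a fully supported measure of finite first moment
are constant \cite{Gui,KV}. Apply Lemma \ref{l:stationary} to an orbit
$K=Gx$ in $X'$. For continuous $\varphi$ on $\Kh$, the function
$g\mapsto\int\varphi\,d(g\nu)$ is bounded and harmonic, so $\nu$ is
invariant. The identity $h(gg'x)=h(gx)+(g^{-1}.h)(g'x)$ then shows that
$\chi(g)=\int h(gx)\,d\nu(h)$ is a homomorphism to $\R$. As $\mu$ is
symmetric, $\ell=\sum_g\mu(g)\chi(g)=0$.

So case (2) holds. The image of $G$ in the isometry group of $\R^q$ is
a finitely generated linear group with no non-abelian free subgroup,
and it is infinite because it has no fixed point. By the Tits
alternative \cite{Tit} it is virtually solvable. Finally, an infinite,
finitely generated, virtually solvable group has a finite index
subgroup which maps onto $\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:torsion}]
Let $M$ bound the orders of the stabilizers, and let $H$ be a torsion
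subgroup. By Theorem \ref{t:laws} every finite subgroup has a fixed
point, so the exponent of $H$ divides $M!$. By Theorem \ref{t:laws}
again, every finitely generated subgroup of $H$ has a fixed point, and
so has order at most $M$. Hence $|H|\le M$.
\end{proof}

\begin{thebibliography}{HIJKW}

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[BM]{BM} M. S. Brodskii and D. P. Milman, \emph{On the center
of a convex set}, Dokl. Akad. Nauk SSSR \textbf{59} (1948).

\bibitem[DL]{DL} D. Descombes and U. Lang, \emph{Convex geodesic
bicombings and hyperbolicity}, Geom. Dedicata \textbf{177} (2015).

\bibitem[Dre]{Dre} A. W. M. Dress, \emph{Trees, tight extensions of
metric spaces, and the cohomological dimension of certain groups}, Adv.
Math. \textbf{53} (1984).

\bibitem[DG]{DG} K. Duda and H. Gui, \emph{Local-to-global fixed point
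properties for graphical C(4)-T(4) and C(6) small cancellation
complexes}, arXiv:2607.11360.

\bibitem[GV]{GV} S. Gaubert and G. Vigeral, \emph{A maximin
characterisation of the escape rate of non-expansive mappings in
metrically convex spaces}, Math. Proc. Cambridge Philos. Soc.
\textbf{152} (2012).

\bibitem[Gro]{Gro} M. Gromov, \emph{Random walk in random groups},
Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[Gui]{Gui} Y. Guivarc'h, \emph{Sur la loi des grands nombres et
le rayon spectral d'une marche al\'eatoire}, Ast\'erisque \textbf{74}
(1980).

\bibitem[Hae]{Hae} T. Haettel, \emph{A link condition for simplicial
complexes, and CUB spaces}, preprint, 2022.

\bibitem[HHP]{HHP} T. Haettel, N. Hoda and H. Petyt, \emph{$\ell^p$
metrics on cell complexes}, preprint, 2023.

\bibitem[HO]{HO} T. Haettel and D. Osajda, \emph{Locally elliptic
actions, torsion groups, and nonpositively curved spaces},
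arXiv:2110.12431.

\bibitem[HIJKW]{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu,
\emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry},
arXiv:2603.26158.

\bibitem[Ize]{Ize} H. Izeki, \emph{Isometric group actions with
vanishing rate of escape on CAT(0) spaces}, Geom. Funct. Anal.
\textbf{33} (2023).

\bibitem[IK]{IK} H. Izeki and A. Karlsson, \emph{Torsion groups of
subexponential growth cannot act on finite-dimensional CAT(0) spaces
without a fixed point}, preprint, 2024.

\bibitem[JL]{JL} M. J{\o}rgensen and U. Lang, \emph{A combinatorial
higher-rank hyperbolicity condition}, arXiv:2206.08153.

\bibitem[KV]{KV} V. A. Kaimanovich and A. M. Vershik, \emph{Random
walks on discrete groups: boundary and entropy}, Ann. Probab.
\textbf{11} (1983).

\bibitem[KL]{KL} A. Karlsson and F. Ledrappier, \emph{Linear drift and
Poisson boundary for random walks}, Pure Appl. Math. Q. \textbf{3}
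(2007).

\bibitem[Kle]{Kle} B. Kleiner, \emph{The local structure of length
spaces with curvature bounded above}, Math. Z. \textbf{231} (1999).

\bibitem[KN]{KN} E. Kohlberg and A. Neyman, \emph{Asymptotic behavior
of nonexpansive mappings in normed linear spaces}, Israel J. Math.
\textbf{38} (1981).

\bibitem[Lan]{Lan} U. Lang, \emph{Injective hulls of certain discrete
metric spaces and groups}, J. Topol. Anal. \textbf{5} (2013).

\bibitem[MT]{MT} J. Maher and G. Tiozzo, \emph{Random walks on weakly
hyperbolic groups}, J. Reine Angew. Math. \textbf{742} (2018).

\bibitem[NOP]{NOP} S. Norin, D. Osajda and P. Przytycki, \emph{Torsion
groups do not act on 2-dimensional CAT(0) complexes}, Duke Math. J.
\textbf{171} (2022).

\bibitem[Osa]{Osa} D. Osajda, \emph{Group cubization}, Duke Math. J.
\textbf{167} (2018).

\bibitem[Sch]{Sch} J. Schillewaert, \emph{A local-to-global fixed point
theorem for CAT(0) spaces with a uniform elliptic gap},
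arXiv:2610.41468.

\bibitem[Tit]{Tit} J. Tits, \emph{Free subgroups in linear groups},
J. Algebra \textbf{20} (1972).

\end{thebibliography}

\end{document}
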